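\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title[Homology of spaces of non-degenerate curves]{Homology of spaces of non-degenerate curves in generalized flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\kg}{\mathfrak k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cc}{\mathsf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
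\newcommand{\Spin}{\operatorname{Spin}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
We compute the integral homology of the space of non-degenerate (locally convex) curves with prescribed initial and final frames in a sphere or a projective space of any dimension. The answer was previously known in dimensions up to three. We also treat integral curves of generic type in the complete flag varieties of the split groups of types $A$, $D$, $E$ and $G_2$. There the rational homology exceeds the prediction of the $h$-principle by exactly one copy of the homology of the loop space of a maximal compact subgroup.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the global topology of spaces of integral curves in flag varieties. Locally these curves are well understood. Doubrov and Zelenko~\cite{DZ} attach a canonical moving frame to every integral curve of constant type, extending Wilczynski's theory of non-degenerate projective curves and linear differential equations. We ask the corresponding global question for curves of generic type: what is the space of all such curves with given endpoints?

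The $h$-principle would say that this space is equivalent to the space of all continuous paths. This is false. Little~\cite{Li} found that closed curves of positive geodesic curvature on $S^2$ fall into three deformation classes instead of two. The components in higher dimensions were determined by B.~and M.~Shapiro~\cite{ShSh}, see also~\cite{An}. By Khesin and Ovsienko~\cite{KO}, components of this kind correspond to the symplectic leaves of the Gelfand--Dickey bracket.

Much less is known about the higher topology. Saldanha and B.~Shapiro~\cite{SS} reduced the problem for spheres to finitely many boundary conditions. Saldanha~\cite{Sa} found the homotopy type for $S^2$, and Alves, Goulart and Saldanha~\cite{AGS} found it for $S^3$. For all spheres, Goulart and Saldanha~\cite{GS} built a cell model, proved that the components are simply connected, and proved the $h$-principle for non-central boundary conditions. The remaining cases include all closed curves. As far as we know, their homology has not been computed for any sphere of dimension at least four.

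We compute it in all dimensions. The idea is to let the endpoint vary. The homology groups then become the stalks of a complex of sheaves on a compact group, and concatenation of curves makes this complex an idempotent for convolution. It is built from constant sheaves and from translates of a single sheaf $\cP$, which comes from the convex curves. The Bruhat decomposition of $\cP$ then determines the answer.

Let us fix the notation. Throughout, $\g$ is a split real simple Lie algebra of type $A_l$ ($l\ge2$), $D_l$, $E_l$ or $G_2$. These are the types of rank $l\geq 2$ in which all non-zero off-diagonal entries of the Cartan matrix are odd. Let $e_i,f_i$ be Chevalley generators and put $a_i=f_i-e_i$. Let $G=KAN$ be the Iwasawa decomposition of the simply connected Lie group with Lie algebra $\g$. The group $K$ is compact and simply connected, and the $a_i$ generate its Lie algebra $\kg$. We put $d=\dim K$. The complete flag variety is $G/B=K/Q$, where $Q$ is the centralizer of $A$ in $K$, a group of order $2^{l+1}$.

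In the language of~\cite{DZ}, we study integral curves of type $\sum f_i$ in $G/B$. These are the projections of the curves $\Gamma$ in $K$ satisfying
\begin{equation}\label{frenet}
\Gamma^{-1}\Gamma'=\kappa_1(t)a_1+\dots+\kappa_l(t)a_l
\end{equation}
with all $\kappa_i>0$. For $\g=\mathfrak{sl}(n,\R)$ we have $K=\Spin(n)$, and \eqref{frenet} is the Frenet equation of a curve $c$ in $S^{n-1}$ with $\det(c,c',\dots,c^{(n-1)})>0$.

Several of our tools have models elsewhere. Idempotents for convolution are used in~\cite{Ta,BD}, following the microlocal cut-off of~\cite{KS}. The recursion of Section~\ref{sec:A} resembles Hogancamp's treatment of categorified Young symmetrizers~\cite{Ho}. The parity rule in Section~\ref{sec:Q} is the one which governs the homology of real flag manifolds~\cite{Ko,RS} and appears in the work of Casian and Kodama on the Toda lattice~\cite{CK}.

Section~\ref{sec:main} contains the statements. In Section~\ref{sec:sheaf} we construct the idempotent and describe its homology sheaves. Section~\ref{sec:A} gives the integral computation for spheres and projective spaces. Section~\ref{sec:Q}, which is independent of it, gives the rational computation for all the types above. Examples follow in Section~\ref{sec:ex}, and Section~\ref{sec:disc} treats closed curves and says what remains open.

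\section{Formulation of the main results}\label{sec:main}
For $z\in K$ let $\cL(z)$ be the space of solutions $\Gamma\colon[0,1]\to K$ of \eqref{frenet} with $\Gamma(0)=1$, $\Gamma(1)=z$ and positive $\kappa_i$ of Sobolev class $H^1$. Any $H^r$ with $r\ge1$ works equally well. Let $\Omega(z)\simeq\Omega K$ be the space of all continuous paths from $1$ to $z$, and put
\[
R_k(z)=\ker\bigl(H_k(\cL(z);\Z)\to H_k(\Omega(z);\Z)\bigr).
\]
By Bott~\cite{Bo}, $H_*(\Omega K;\Z)$ is free and lies in even degrees. Its Poincar\'e series is $\Pi(t)=\prod_i(1-t^{d_i-1})^{-1}$, where the $d_i$ are the degrees of the exterior generators of $H^*(K;\QQ)$.

We recall the Bruhat decomposition of $K=G/AN$; see~\cite{RS}. Put
\[
\gamma_i(t)=\exp(ta_i),\qquad \sigma_i=\gamma_i(\pi/2),\qquad \eps_i=\gamma_i(\pi).
\]
The $\sigma_i$ satisfy the braid relations and the $\eps_i$ generate $Q$. Each $q\in Q$ satisfies $\Ad(q)a_i=\pm a_i$, and we say that $q$ \emph{reverses} $a_i$ if the sign is minus. The element $\eps_j$ reverses $a_i$ exactly when $i$ and $j$ are adjacent in the Dynkin diagram. Let $Z\subset Q$ consist of the elements which reverse no $a_i$, that is, which are central in $K$.

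For a reduced word $w=s_{i_1}\cdots s_{i_\ell}$ in the Weyl group $W$, the map
\begin{equation}\label{cube}
(t_1,\dots,t_\ell)\mapsto\gamma_{i_1}(t_1)\cdots\gamma_{i_\ell}(t_\ell)
\end{equation}
is a diffeomorphism of $(0,\pi)^\ell$ onto the $N$-orbit $C_w$ of $\sigma_w=\sigma_{i_1}\cdots\sigma_{i_\ell}$. The sets $qC_w$ are the cells of a CW decomposition of $K$ with vertex set $Q$, and the closed cubes give the characteristic maps. This decomposition is preserved by inversion and by left and right translations by $Q$. Replacing all $t_j$ by $-t_j$ in \eqref{cube} gives a cell $C_w^-$, and
\[
C_w=\hat w\,C_w^-,\qquad\text{where }\ \hat w=\sigma_w\sigma_{w^{-1}}\in Q.
\]
Let $I(w)$ be the set of roots $\beta>0$ with $w^{-1}\beta<0$. Induction on the length shows that
\begin{equation}\label{parity}
\hat w\text{ reverses }a_i\iff\sum_{\beta\in I(w)}\langle\alpha_i,\beta^\vee\rangle\text{ is odd}.
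\end{equation}
In particular, $q_0=\sigma_{w_0}^2$ lies in $Z$, where $w_0$ is the longest element.

\begin{thm}\label{thm1}
Let $\g$ be of type $A_l$ $(l\ge2)$, $D_l$, $E_l$ or $G_2$.
\begin{enumerate}
\item For every $z\in K$ the inclusion $\cL(z)\subset\Omega(z)$ induces a split surjection on integral homology. Thus $H_*(\cL(z))\cong H_*(\Omega K)\oplus R_*(z)$.
\item If $z\in qC_w^-$, then $R_*(z)\cong R_*(q)$, and this group vanishes unless $q\in Z$.
\item There is an isomorphism of graded vector spaces
\[
\bigoplus_{q\in Z}R_*(q)\otimes\QQ\cong H_*(\Omega K;\QQ).
\]
\end{enumerate}
\end{thm}

Thus $\bigsqcup_{q\in Q}\cL(q)$ has Poincar\'e series $(2^{l+1}+1)\Pi(t)$, while the loop space of $G/B$ has Poincar\'e series $2^{l+1}\Pi(t)$.

For spheres we determine each group over $\Z$. Let $\zeta$ be the non-trivial element of the kernel of $\Spin(n)\to SO(n)$, and for $2\le m\le n$ put
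\[
J_m=\sigma_{m-1}\cdots\sigma_2\,\sigma_1^2\,\sigma_2\cdots\sigma_{m-1}.
\]
For odd $n$ we have $Z=\{1,\zeta\}$. For even $n$ the element $J_n$ is a lift of $-I$, and $Z=\{1,\zeta,J_n,\zeta J_n\}$.

\begin{thm}\label{thm2}
Let $K=\Spin(n)$, $n\ge3$. All groups $R_k(q)$ are free abelian of finite rank, and in $\Z[Z][[t]]$ we have
\[
\sum_{q,k}\rk R_k(q)\;q\,t^k=
\begin{cases}
\displaystyle q_0\prod_{j=1}^{r}\frac1{1-\zeta^jt^{4j-2}}, & n=2r+1,\\[3ex]
\displaystyle \frac{q_0}{1-J_nt^{n-2}}\prod_{j=1}^{r-1}\frac1{1-\zeta^jt^{4j-2}}, & n=2r.
\end{cases}
\]
\end{thm}

The proofs of both theorems use none of the earlier results on $\cL(z)$. Combined with those results they give the following.

\begin{cor}
Let $K=\Spin(n)$. Every $\cL(z)$ has the homotopy type of a CW complex with even-dimensional cells only, counted by Theorems~\ref{thm1} and~\ref{thm2}. The spaces $\cL(z)$ have exactly three homotopy types for odd $n$, and exactly five for even $n\ge6$.
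\end{cor}
\begin{proof}
The components are simply connected~\cite{GS} and have free homology in even degrees, so the first claim follows from~\cite[Proposition~4C.1]{Ha}. Each $\cL(z)$ is equivalent to some $\cL(q)$ with $q\in Q$~\cite{SS}, and $\cL(q)\simeq\Omega K$ for $q\notin Z$~\cite{GS}. For $q\in Z$ the groups $R_*(q)$ begin in the degrees $0,2$ if $n$ is odd, and in the degrees $0,2,n-2,n$ if $n$ is even.
\end{proof}

\section{The idempotent of positive paths}\label{sec:sheaf}
\subsection{Construction}
Let $D(K)$ be the unbounded derived category of sheaves of abelian groups on $K$. We write $\cH_k=\cH^{-k}$ for the homology sheaves, and $\Z_S$ for the constant sheaf on a locally closed set $S$, extended by zero. The convolution $F*F'$ is the direct image of $F\boxtimes F'$ under multiplication. Its unit is $\delta=\Z_{\{1\}}$. Left and right translates of $F$ are written $gF$ and $Fg$. A complex is \emph{cellular} if its homology sheaves are constant on each cell.

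A metrizable space $Y$ with a continuous map $p\colon Y\to K$ defines an object $[Y]\in D(K)$, functorial in $Y$, such that $R\Gamma_c(V,[Y])=C_*(p^{-1}V)$ for all open $V\subset K$. This is Verdier duality~\cite[Theorem~5.5.5.1]{Lu} applied to the cosheaf of singular chains. We have
\begin{equation}\label{stalk}
[Y]_z=C_*(Y,\,Y\smallsetminus p^{-1}z),\qquad [Y]*[Y']=[Y\times Y'].
\end{equation}

Let $\cU$ be the convex cone of all $\kappa\in L^1([0,1],\R^l)$ with $\kappa_i\ge0$. Let $\Gamma_\kappa$ be the solution of \eqref{frenet} starting at $1$. We regard $\cU$ as a space over $K$ by means of $\ev(\kappa)=\Gamma_\kappa(1)$, and set
\[
\cK=[\cU].
\]
The point $0\in\cU$ gives a morphism $u\colon\delta\to\cK$. Since $\cU$ is contractible, $u$ induces an isomorphism $\Z\cong R\Gamma(K,\cK)$.

\begin{lem}\label{lem:stalk}
The complex $\cK$ is cellular, and $\cH_{k+d}(\cK)_z\cong H_k(\cL(z))$. In particular, $\cK\in D^{\le-d}$.
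\end{lem}
\begin{proof}
The action of $G$ on $K=G/AN$ multiplies each left-invariant vector field $a_i$ by a positive function, because $AN$ acts on the class of $f_i$ in $\g/(\mathfrak a+\mathfrak n)$ by positive scalars. The group $N$ fixes $1$. Hence it acts continuously on $\cU$, and $\ev$ is equivariant. So $\cK$ is $N$-equivariant, and therefore cellular.

Let $\cU^+$ be the open convex set of positive $\kappa$ in the Hilbert space $H^1$. It is dense in $\cU$. For any open $O\subset\cU$, the map $O\cap\cU^+\to O$ is a weak equivalence: approximate maps of finite simplicial complexes by piecewise affine maps with vertices in $\cU^+$. Thus $\cK=[\cU^+]$.

We claim that $\ev$ is a submersion on $\cU^+$. A covector annihilating the image of its differential gives a curve $\lambda(t)=\lambda_0\circ\Ad\Gamma_\kappa(t)$ in $\kg^*$ with $\langle\lambda(t),a_i\rangle=0$ for all $i$ and $t$. It satisfies
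\[
\tfrac d{dt}\langle\lambda,\xi\rangle=\bigl\langle\lambda,[\textstyle\sum\kappa_ia_i,\xi]\bigr\rangle,\qquad\xi\in\kg.
\]
Filter $\kg$ by the height of roots. The associated graded algebra is $\bigoplus_{h\ge1}\g_{-h}$, and $\ad(\sum\kappa_if_i)\colon\g_{-h}\to\g_{-h-1}$ is onto by $\mathfrak{sl}_2$-theory. Induction on $h$ gives $\lambda=0$.

So $\cL(z)$ is a closed submanifold of $\cU^+$ of codimension $d$ with trivial normal bundle. The formula follows from \eqref{stalk} and the Thom isomorphism.
\end{proof}

For $0\le r\le s\le1$ put $\kappa^{[r,s]}(t)=(s-r)\kappa(r+(s-r)t)$. This depends continuously on $(\kappa,r,s)$. Let $\kappa\#\eta$ be the concatenation, defined by $(\kappa\#\eta)^{[0,1/2]}=\kappa$ and $(\kappa\#\eta)^{[1/2,1]}=\eta$.

\begin{lem}\label{lem:idem}
Let $Y\subset\cU$ be non-empty and stable under all maps $\kappa\mapsto\kappa^{[r,s]}$. Then the point $0\in Y$ induces isomorphisms $\cK\to\cK*[Y]$ and $\cK\to[Y]*\cK$.
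\end{lem}
\begin{proof}
We show that $\kappa\mapsto(\kappa,0)$ and $(\kappa,\eta)\mapsto\kappa\#\eta$ are inverse homotopy equivalences over $K$ between $\cU$ and $\cU\times Y$. The family $\kappa^{[0,s]}\#\kappa^{[s,1]}$, $1/2\le s\le1$, joins $\kappa$ to $\kappa\#0$. The family $(\kappa\#\eta^{[0,s]},\eta^{[s,1]})$, $0\le s\le 1$, joins $(\kappa\#0,\eta)$ to $(\kappa\#\eta,0)$. Neither moves the endpoint. The other side is symmetric.
\end{proof}

\begin{dfn}
An object $F$ is \emph{right local} if $u$ induces an isomorphism $F\to F*\cK$, and \emph{left local} if it induces an isomorphism $F\to\cK*F$.
\end{dfn}

Constant sheaves are local on both sides. So is $\cK$, by Lemma~\ref{lem:idem} with $Y=\cU$. Hence every $F*\cK$ is right local.

Now take for $Y$ the constant functions with $0\le\kappa_i<\pi$ and all other components zero. Then $[Y]$ is $T_i=\Z_{\gamma_i(0,\pi)}[1]$, and the cone of $\delta\to T_i$ is $\Z_{\gamma_i[0,\pi)}[1]$. Therefore, for all $x\in K$,
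\begin{equation}\label{arc}
\begin{aligned}
R\Gamma_c\bigl(x\gamma_i(-\pi,0],F\bigr)&=0\quad\text{if $F$ is right local},\\
R\Gamma_c\bigl(\gamma_i(-\pi,0]\,x,F\bigr)&=0\quad\text{if $F$ is left local}.
\end{aligned}
\end{equation}
By \eqref{cube}, $\Z_{C_w}[\ell(w)]$ is a convolution of the objects $T_i$. Hence
\begin{equation}\label{absorb}
\Z_{qC_w}*F\cong qF[-\ell(w)]\quad\text{if $F$ is left local}.
\end{equation}
Filtering by cells, we see that $F'*F$ is cellular whenever $F'$ is cellular and $F$ is cellular and left local.

\begin{lem}\label{lem:trunc}
The homology sheaves of a right local complex are right local. Conversely, a complex in some $D^{\le m}$ with right local homology sheaves is right local. The same holds on the left.
\end{lem}
\begin{proof}
Since $\cK\in D^{\le-d}$ and $\dim K=d$, convolution with $\cK$ preserves each $D^{\le m}$. Let $F$ be right local and $F'=\tau^{\le m}F$. The map $F'*\cK\to F*\cK\cong F$ then factors through $F'$. This exhibits $F'$ as a retract of $F'*\cK$, so $F'$ is right local. Cones of right local objects are right local, which proves the first claim. For the converse, the cone of $F\to F*\cK$ does not change when $F$ is replaced by $\tau^{\le j}F$. So it lies in $D^{\le j}$ for every $j$, and it vanishes.
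\end{proof}

\subsection{Local sheaves}
Let $\cA$ be the category of right local cellular sheaves. By Lemma~\ref{lem:trunc} it is closed under kernels and cokernels. It is also closed under direct sums and left translations by $Q$.

A path which starts at $x$ and then stays in one cell gives a \emph{generization map} from $F_x$ to the group of sections of $F$ over that cell. For $F\in\cA$, $x\in qC_w^-$ and $ws_i>w$, formula \eqref{arc} says that the generization along $x\gamma_i(-t)$, into the cell $qC^-_{ws_i}$, is an isomorphism. We call these generizations \emph{backward}. It follows that
\begin{equation}\label{vertex}
F_z\cong F_q\quad\text{for all }z\in qC_w^-.
\end{equation}
In particular, $F=0$ if $F$ vanishes at all vertices, or on all open cells.

Define $L_i\colon F_q\to F_{q\eps_i}$ as the generization from $q$ to the edge $q\gamma_i(0,\pi)$, followed by the inverse of the backward generization from $q\eps_i$. We regard $L_i$ as an operator on $\bigoplus_{q\in Q}F_q$.

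\begin{lem}\label{lem:E}
Let $F\in\cA$.
\begin{enumerate}
\item The operator $E=L_i^4$ is independent of $i$, preserves each $F_q$, and satisfies $E^2=E$ and $EL_i=L_iE=L_i$.
\item The global sections of $F$ form a constant subsheaf $F^\circ$ with stalks $EF_q$. All $L_i$ vanish on $F/F^\circ$.
\item If $F$ is also left local, then $(1-E)F_q=0$ for $q\notin Z$.
\end{enumerate}
\end{lem}
\begin{proof}
For $i\neq j$, pull $F$ back to the square $[0,\pi]^2$ by $(s,t)\mapsto q\gamma_i(s)\gamma_j(t)$. The sides $t=0$, $s=0$ and $s=\pi$ are positively oriented edges. The side $t=\pi$ is $q\eps_j\gamma_i(\mp s)$, with the minus sign exactly when $i$ and $j$ are adjacent. By \eqref{arc}, the generization from this side to the interior is an isomorphism. Computing the generization from the vertex $q$ to the interior in two ways, we get
\begin{equation}\label{rel}
L_iL_jL_i=L_j\ \text{ for adjacent $i,j$},\qquad L_iL_j=L_jL_i\ \text{ otherwise}.
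\end{equation}
For adjacent indices, $a=L_i$ and $b=L_j$ satisfy $aba=b$ and $bab=a$. Hence $a^2=abab=b^2$ and $a=b^2ab^2=a^5$. The $\eps_i$ satisfy the same relations, so $\eps_i^4=1$. Since the Dynkin diagram is connected, (1) follows.

Cells of dimension at least two have no compactly supported cohomology in degrees $0$ and $1$. So a global section is the same as a section over the $1$-skeleton, that is, a family $m_q\in F_q$ with $L_im_q=m_{q\eps_i}$. Such a family lies in the image of $E$. On this image the $L_i$ are invertible, so they define a local system on the $1$-skeleton. Its monodromy around each $2$-cell is trivial by \eqref{rel}. As $K$ is simply connected, each element of $EF_q$ extends to a unique global section. The map from the constant sheaf of global sections to $F$ is injective at the vertices, hence injective. This gives (2).

If $q$ reverses $a_i$, then $\gamma_i(-\pi,0]\,q=q\gamma_i[0,\pi)$. For left local $F$, the operator $L_i$ is then injective on $F_q$ by \eqref{arc}. It kills $(1-E)F_q$, which proves (3).
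\end{proof}

By the lemma, $F\mapsto F^\circ$ and $F\mapsto F/F^\circ$ are exact functors on $\cA$. Put
\[
\cH=\cH_d(\cK),\qquad\cP=q_0^{-1}(\cH/\cH^\circ).
\]
Both sheaves are cellular and local on both sides.

\begin{lem}\label{lem:P}
The sheaf $\cP$ has stalk $\Z$ on each cell $C_w^-$ and vanishes on all other cells. There are generators $p_w$ over $C_w^-$ with the following property. If deleting the $j$-th letter of a reduced word for $w$ gives a reduced word for $w'$, then the generization from the face $t_j=0$ of the cube for $C_w^-$ sends $p_{w'}$ to $p_w$.
\end{lem}
\begin{proof}
Let $C=C_{w_0}=q_0C_{w_0}^-$ and $F=\cH/\cH^\circ$. By \eqref{absorb}, $\cK\cong[Y]$, where $Y=C\times\cU$ is the space of paths $x\Gamma_\kappa$ starting in $C$, mapped to $K$ by the endpoint. Recording the endpoint and $\kappa$ identifies $Y$ with an open subset of $K\times\cU$. So $\cH_z$ is free on the path components of the fibre $Y_z$. The class $[x,\kappa]$ of a path depends continuously on $(x,\kappa)$, as a point of the \'etale space of $\cH$.

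\emph{Upper bound.} Appending a fixed $\eta\in\cU$ defines a morphism from a right translate of $\cH$ to $\cH$. Morphisms preserve global sections. So if an initial segment of a path has zero class in $F$, then so does the whole path.

Consider a path ending in an open cell. A small perturbation does not change its class as a section of $F$ over that cell. We may therefore take $\kappa$ smooth and, by moving $x$, make the path transversal to all cells.

Suppose the path leaves $C$. It does so by crossing a cell $C'$ of codimension one, which lies over some $s_iw_0\in W$. The two sides of $C'$ are $\gamma_i(0,\pi)C'$ and $\gamma_i(-\pi,0)C'$, so the path enters $\eps_i^{\pm1}C$. Since $\eps_i^{\pm1}q_0\notin Z$, the sheaf $F$ vanishes there by Lemma~\ref{lem:E}(3) and \eqref{vertex}. So the class of the path is zero. If instead the path stays in $C$, then shortening it shows that its class is the section $p=[x,0]$, which is independent of $x\in C$.

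Thus $F$ vanishes on all open cells except $C$, where it is generated by $p$. The group $F_{q_0}\cong(1-E)\cH_{q_0}$ is torsion-free, so it is $0$ or $\Z$.

\emph{Non-vanishing.} If $F=0$, then $\cH$ is constant, with stalk $H^d(K,\cH)=H^0(K,\cK)=\Z$. So it suffices to show that $Y_z$ is disconnected for $z\in C$.

Identify the open orbit $C$ with $N$. Our paths in $C$ become solutions of $g'=g\sum v_i(t)\xi_i$ with $v_i\ge0$, where the $\xi_i=\Ad(\sigma_{w_0})f_i$ are simple root vectors. Let $\phi\colon N\to\R$ be the homomorphism with $d\phi(\xi_i)=1$. In a left-invariant metric, the length of such a path is at most a constant times the increment of $\phi$. So paths in $C$ whose endpoints lie in a compact subset of $C$ stay in a compact subset of $C$.

It follows that the paths contained in $C$ form a closed subset of $Y_z$. This subset is also open, and it contains the constant path. It does not contain the loop $z\gamma_1[0,4\pi]$, since $\phi$ increases along non-constant paths. So $Y_z$ is disconnected. With \eqref{vertex}, this determines all stalks of $\cP$.

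\emph{Generators.} Over $C$ every path has class $0$ or $p$. Backward generizations are isomorphisms which take classes of paths to classes of paths. Hence over each $q_0C_w^-$ every path has class $0$ or one fixed generator. Let $p_w$ be its translate by $q_0^{-1}$. The generator of $\cP_1$ extends to a section near $1$ whose values are classes of paths. By successive backward generizations, this section is non-zero on the part of the open cube near the origin, for every reduced word. So it equals $p_w$ there. This implies the last claim.
\end{proof}

\begin{lem}\label{lem:class}
If $F\in\cA$ and $F^\circ=0$, then $F\cong\bigoplus_{q\in Q}F_q\otimes q\cP$ and $R\Gamma(K,F)=0$.
\end{lem}
\begin{proof}
A section over an open cell is a morphism $\Z_{qC_{w_0}}\to F$. It factors through $\Z_{qC_{w_0}}*\cK\cong q\cK[-d]$, hence through $q\cH$, and hence through $qq_0\cP$. The sum of all these maps is onto on the open cells, so it is onto. The same argument applies to its kernel. Thus $F$ is the cokernel of a morphism between sums of translates of $\cP$. Such a morphism is determined by its values at the vertices, so it is given by one integer matrix for each $q$. This gives the first claim.

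On each circle $x\gamma_1(\R)$ the sheaf $\cP$ is either zero or the constant sheaf on a half-open arc. So the direct image of $F$ on $K/\gamma_1(\R)$ vanishes.
\end{proof}

The anti-automorphism of $K$ fixing all $\gamma_i(t)$ permutes the cells and corresponds to time reversal on $\cU$. So it preserves $\cK$ and $\cP$, and Lemma~\ref{lem:class} has a mirror version for left local sheaves, with the same sheaf $\cP$.

\subsection{Proof of Theorem~\ref{thm1}, parts (1) and (2)}\label{ss:proof}
Let $F\in D^{\le m}$ be cellular and right local, with $R\Gamma(K,F)=0$. We claim that $\cH_k(F)^\circ=0$ for all $k$. Indeed, $H^p(K,\cH_k(F))=H^p(K,\cH_k(F)^\circ)$ by Lemma~\ref{lem:class}. If $k$ were minimal with $\cH_k(F)^\circ\ne0$, the non-zero term $H^d(K,\cH_k(F))$ would survive in the hypercohomology spectral sequence.

Let $PK\to K$ be the path fibration. The sheaves $\cH_{k+d}([PK])$ are constant with stalks $H_k(\Omega(z))$, so $[PK]$ is right local. The map $\cU\to PK$ induces $\cK\to[PK]$. By naturality of the Thom isomorphism, on stalks this is the map induced by $\cL(z)\subset\Omega(z)$.

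Both $\cU$ and $PK$ are contractible, so the claim applies to the cone. By exactness, $\cH_{k+d}(\cK)^\circ$ maps isomorphically onto $\cH_{k+d}([PK])$. Lemmas~\ref{lem:E}(3) and~\ref{lem:class} now give
\begin{equation}\label{split}
\cH_{k+d}(\cK)\cong \bigl(H_k(\Omega K)\otimes\Z_K\bigr)\ \oplus\ \bigoplus_{q\in Z}R_k(q)\otimes q\cP.
\end{equation}
Taking stalks proves (1) and (2).\qed

\section{Curves in spheres and projective spaces}\label{sec:A}
In this section $K=\Spin(n)$, and $Q$ is the preimage of the diagonal subgroup of $SO(n)$. Let $K_m=\Spin(m)$ be the subgroup generated by $\gamma_1,\dots,\gamma_{m-1}$. For $m\ge3$ let $\cK_m$ and $\cP_m$ be the objects constructed above for $K_m$, extended by zero to $K$. Put $\cP_2=\Z_{\gamma_1(-\pi,0]}$ and $\cP_1=\delta$.

The image of $J_m$ in $SO(m)$ is $\operatorname{diag}(-1,\dots,-1,(-1)^{m-1})$. So $J_m$ centralizes $K_{m-1}$, and the $J_m$ commute with each other. The usual factorization of the full twist in the braid group gives $q_0=J_2\cdots J_n$. The element $J_{2j}$ lifts a rotation by $\pi$ in $j$ orthogonal planes, and it reverses $a_{2j}$ if $2j<n$. Therefore
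\begin{equation}\label{J}
J_{2j+1}=\sigma_{2j}J_{2j}\sigma_{2j}=J_{2j},\qquad J_{2j}^2=\zeta^j.
\end{equation}

\subsection{The recursion}
For $1\le m\le n$ define the right local cellular complex
\[
\cM_m=(J_{m+1}\cdots J_n)^{-1}\,\cP_m*\cK\,\bigl[\tbinom m2-\tbinom n2\bigr].
\]
These complexes interpolate between $\cM_1=q_0^{-1}\cK[-d]$, which we want to compute, and $\cM_n=\cP$, which we know.

\begin{lem}\label{lem:tri}
For $2\le m\le n$ there is a distinguished triangle
\[
J_m\cM_{m-1}[m-2]\to\cM_{m-1}\to\cM_m\to.
\]
\end{lem}
\begin{proof}
Let $c_j=s_{m-1}s_{m-2}\cdots s_{m-j}$ for $0\le j\le m-1$. We first show that $\cP_m$ has a filtration with quotients $\cP_{m-1}*\Z_{C^-_{c_j}}$, in which $j=m-1$ gives the subobject and $j=0$ the final quotient. This is clear for $m=2$, so let $m\ge3$.

The last row of a matrix defines the fibration $K_m\to K_{m-1}\backslash K_m=S^{m-1}$. It maps $C^-_{c_j}$ diffeomorphically onto an open hemisphere of the $j$-th sphere in a coordinate flag $S^0\subset\dots\subset S^{m-1}$. Filter $\cP_m$ by the preimages of these spheres. Every $w\in S_m$ is uniquely a product $vc_j$ with $v\in S_{m-1}$, and then $C_w^-=C_v^-C_{c_j}^-$. So the $j$-th quotient is extended by zero from
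\[
K_{m-1}C_{c_j}^-\cong K_{m-1}\times C^-_{c_j}.
\]
It is constant along the contractible second factor. Hence it is pulled back from a cellular sheaf $F_j$ on $K_{m-1}$, which has the same stalks as $\cP_{m-1}$.

If $m=3$, then $F_j\cong\cP_2$ by \eqref{arc}. If $m>3$, then $\cP_m$ is left local with respect to $\cK_{m-1}$ by Lemma~\ref{lem:idem}. So is its restriction to any coset $K_{m-1}y$. Hence $F_j$ is left local, and $F_j\cong\cP_{m-1}$ by the mirror version of Lemma~\ref{lem:class}.

Now convolve the filtration with $\cK$. By \eqref{absorb}, the quotients become
\[
\cP_{m-1}*(\hat c_j^{-1}\cK)[-j].
\]
We claim that they vanish for $0<j<m-1$. In this range $\hat c_j$ reverses $a_i$ for $i=m-j-1$, by \eqref{parity}, and $1\le i\le m-2$. Conjugating $\delta\to T_i$ by $\hat c_j^{-1}$ gives a morphism
\[
\nu\colon\delta\to\Z_{\gamma_i(-\pi,0)}[1]=T_i\,\eps_i^{-1}
\]
such that $\nu*(\hat c_j^{-1}\cK)$ is an isomorphism. On the other hand, $\cP_{m-1}*T_i\cong\cP_{m-1}$, so $\cP_{m-1}*\nu$ is a morphism of sheaves $\cP_{m-1}\to\cP_{m-1}\eps_i^{-1}$. These sheaves never have non-zero stalks at the same point, because $\bigcup C_w^-$ projects injectively to $K/Q$. So $\cP_{m-1}*\nu=0$. The morphism $\cP_{m-1}*\nu*(\hat c_j^{-1}\cK)$ is thus both zero and invertible, which proves the claim.

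Only $j=0$ and $j=m-1$ remain. Since $\hat c_{m-1}=J_m$ centralizes $K_{m-1}$, we obtain a triangle
\[
J_m^{-1}\cP_{m-1}*\cK[1-m]\to\cP_m*\cK\to\cP_{m-1}*\cK\to.
\]
Rotating, shifting and translating it gives the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}
For a right local cellular complex $F$ put
\[
\cc_k(F)=\bigoplus_{q\in Q}(1-E)\cH_k(F)_q,
\]
and call $q$ the \emph{weight} of the corresponding summand. The functor $\cc$ turns triangles into long exact sequences preserving weights. Left translation of $F$ multiplies the weights on the left. The graded groups $\cc(\cM_m)$ are bounded below. The group $\cc(\cM_n)$ is $\Z$, in degree $0$ and weight $1$. By \eqref{split}, the part of $\cc_k(\cM_1)$ of weight $q$ is $R_k(q_0q)$.

Call a graded group $S$ with weights \emph{even} if it is free of finite rank in each degree, vanishes in odd degrees, and has only weights in $Z$. In this case let $\chi(S)$ be the generating series of its ranks. We use the following observation. Suppose $S$ is bounded below, $S'$ is even, $c\in Z$, $b>0$ is even, and there is a long exact sequence
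\begin{equation}\label{les}
\cdots\to S'_{k+1}\to c\,S_{k-b}\to S_k\to S'_k\to c\,S_{k-b-1}\to\cdots.
\end{equation}
Then $S$ is even and $\chi(S)=\chi(S')/(1-ct^b)$. Indeed, for odd $k$ the map $cS_{k-b}\to S_k$ is onto, so $S_k=0$ by induction. The sequence then breaks into short exact sequences.

If $n$ is even, Lemma~\ref{lem:tri} with $m=n$ gives a sequence of this form. So $\cc(\cM_{n-1})$ is even, with series $(1-J_nt^{n-2})^{-1}$.

We now descend in steps of two. Let $3\le m=2j+1\le n$, assume that $\cc(\cM_m)$ is even, and put $S=\cc(\cM_{m-2})$. Let $Q'\subset Q$ be the subgroup of elements whose diagonal entries in the positions $m-1,\dots,n$ are all equal. It contains $Z$ and $J_2,\dots,J_{m-2}$, but not $J_{m-1}$.

The weights of $\cc(\cM_1)$ lie in $Z$, so Lemma~\ref{lem:tri} shows that the weights of $S$ lie in $Q'$. Hence $S$ and $J_{m-1}S$ have no weight in common. The triangle with index $m-1$ therefore gives
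\[
\cc_k(\cM_{m-1})\cong S_k\oplus J_{m-1}S_{k-m+2}.
\]
Insert this into the long exact sequence of the triangle with index $m$, and keep only the weights in $Q'$. By \eqref{J}, the result is \eqref{les} with
\[
S'=\cc(\cM_m),\qquad c=J_mJ_{m-1}=\zeta^j,\qquad b=2m-4=4j-2.
\]
So $\cc(\cM_{m-2})$ is even, and its series is that of $\cc(\cM_m)$ divided by $1-\zeta^jt^{4j-2}$. Continuing down to $\cM_1$ proves the theorem.\qed

\section{Rational homology for general flag varieties}\label{sec:Q}
\subsection{The convolution square of $\cP$}
\begin{lem}\label{lem:square}
The complex $\bigoplus_{q\in Q}(\cP*\cP)_q$ is computed by the cellular cochain complex of $G/B$ with its differential divided by $2$. Only $q\in Z$ contribute, and the rational cohomology is $H^*(K;\QQ)$.
\end{lem}
\begin{proof}
We have $(\cP*\cP)_q=R\Gamma(K,F^q)$, where $F^q$ is the cellular sheaf with stalks $F^q_x=\cP_{qx}\otimes\cP_{x^{-1}}$. This stalk is non-zero exactly when $x\in C_w$ for some $w$ and $q=\hat w^{-1}$. So the cellular cochain complex of $\bigoplus_q F^q$ has one generator $p_w\otimes p_{w^{-1}}$ of degree $\ell(w)$ for each $w\in W$.

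We compute the differential on the cube \eqref{cube}. Only those faces contribute for which deleting the corresponding letter leaves a reduced word. So let $w=v_1s_iv_2$ and $w'=v_1v_2$ be reduced, with $s_i$ in the $j$-th place. The place is determined by $w'$. Let $\theta=\pm1$ be the incidence sign of the face $t_j=0$, whose interior is $C_{w'}$. The face $t_j=\pi$ is another lift of the same Bruhat cell, and $F^q$ vanishes on it.

If $\hat w\ne\hat w'$, the coefficient is $0$. Suppose $\hat w=\hat w'=q^{-1}$. Translation by $q$ carries the cube for $C_w$ to the cube for $C_w^-$, up to reflections $t_k\mapsto\pi-t_k$. Our face goes to $C^-_{w'}$, so it remains the face $t_j=0$. Lemma~\ref{lem:P} then applies to both tensor factors, and the coefficient is $\theta$. Now
\[
\hat w=\sigma_{v_1}\sigma_i\hat v_2\sigma_i\sigma_{v_1^{-1}},\qquad\hat w'=\sigma_{v_1}\hat v_2\sigma_{v_1^{-1}}.
\]
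So $\hat w=\hat w'$ exactly when $\hat v_2$ reverses $a_i$. By \eqref{parity}, this means that $\sum_{\beta\in I(v_2)}\langle\alpha_i,\beta^\vee\rangle$ is odd.

In $G/B$ both faces contribute. Their parametrizations differ by the action of $\eps_i$ on the Bruhat cell of $v_2$. This action has degree $(-1)^h$, where $h=\sum_{\beta\in I(v_2)}\langle\beta,\alpha_i^\vee\rangle$. So the incidence number in $G/B$ is $\theta(1-(-1)^h)$. In our types $\langle\beta,\alpha^\vee\rangle\equiv\langle\alpha,\beta^\vee\rangle\pmod 2$ for all roots, and the first claim follows.

Since $K$ is connected, $H^*(K/Q;\QQ)=H^*(K;\QQ)$. Finally, $\cP*\cP$ is local on both sides and $R\Gamma(K,\cP*\cP)=0$. By the claim in Subsection~\ref{ss:proof} and Lemma~\ref{lem:E}(3), its stalks at $q\notin Z$ vanish.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}, part (3)}
We use rational coefficients and work in the stable $\infty$-category of sheaves. Let $\varpi\colon K\to K/Z$ be the projection, $\bar\cK=\varpi_*\cK$ and $\bar\cP=\varpi_*\cP$. Let $\cC$ consist of the complexes on $K/Z$ whose pull-backs are cellular and local on both sides. It is closed under colimits and convolution, and it is monoidal with unit $\bar\cK$; see~\cite[\S5.4.3]{Lu}.

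Fix $x\in C_{w_0}$. Convolution with the idempotent $\cK$ is left adjoint to the inclusion of the right local objects. So \eqref{absorb} gives, for $F\in\cC$,
\begin{equation}\label{corep}
R\Hom(\bar\cK,F)=R\Hom(\QQ_{C_{w_0}}[d],\varpi^*F)=F_{\varpi(x)}[-d].
\end{equation}
This functor preserves colimits. If it vanishes on $F$, then the homology sheaves of $\varpi^*F$ vanish on $Z$, and hence everywhere by Lemma~\ref{lem:E}. So the unit of $\cC$ is a compact generator. By~\cite[Proposition~7.1.2.6]{Lu}, the functor \eqref{corep} is then a monoidal equivalence between $\cC$ and the modules over the $E_2$-algebra $\Lambda_0=R\Hom(\bar\cK,\bar\cK)$.

By \eqref{split} and Lemma~\ref{lem:P}, $\cH=\QQ_K\oplus q_0\cP$. Let $e\in H_0(\Lambda_0)=\operatorname{End}(\varpi_*\cH)$ be the projection onto $\bar\cP$, and put $\Lambda=\Lambda_0[e^{-1}]$. Again by \eqref{split},
\[
H_k(\Lambda)=\Hom\bigl(\bar\cP,\cH_{k+d}(\bar\cK)\bigr)=\bigoplus_{q\in Z}R_k(q)\otimes\QQ.
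\]
Thus $\Lambda$ is a connective $E_2$-algebra with $H_0(\Lambda)=\QQ$. Truncation makes it augmented, and the augmentation module $\QQ$ corresponds to $\bar\cP[d]$. Let $H$ be the homology of the bar construction $\QQ\otimes^L_\Lambda\QQ$. By \eqref{corep}, Lemma~\ref{lem:square} and Poincar\'e duality,
\[
H_k\cong H^{d-k}(K;\QQ)\cong H_k(K;\QQ).
\]

The bar construction of an augmented $E_2$-algebra is a bialgebra. Indeed, such an algebra is an algebra object in augmented associative algebras, and the bar construction is a monoidal functor from these to coalgebras~\cite[\S\S5.1.2, 5.2.2--5.2.3]{Lu}. So the dual $H^\vee$ is a finite-dimensional connected graded Hopf algebra.

Filter $H^\vee$ by the powers of its augmentation ideal. Then $\gr H^\vee$ is primitively generated. By the Milnor--Moore theorem~\cite{MM}, it is the enveloping algebra of a graded Lie algebra. As it is finite-dimensional, this Lie algebra lies in odd degrees, and $\gr H^\vee$ is an exterior algebra. Comparing Poincar\'e polynomials shows that its generators have the degrees $d_i$.

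Finally, $\Lambda$ is the cobar construction of its bar construction. So there are spectral sequences
\[
\Ext_{\gr H^\vee}(\QQ,\QQ)\Rightarrow\Ext_{H^\vee}(\QQ,\QQ)\Rightarrow H_*(\Lambda).
\]
They converge because $H_1=0$, which makes the filtrations finite in each degree. The initial term is a polynomial algebra on generators of the even total degrees $d_i-1$. So both sequences degenerate, and $H_*(\Lambda)$ has Poincar\'e series $\Pi(t)$.\qed

\section{Examples}\label{sec:ex}
\subsection{Spheres of dimension two and three}
For $n=3$ we have $q_0=\zeta$. The group $R_*(\zeta)$ has one generator in each of the degrees $0,4,8,\dots$, and $R_*(1)$ has one in each of the degrees $2,6,10,\dots$. This agrees with Saldanha's equivalences~\cite{Sa}
\[
\cL(\zeta)\simeq\Omega S^3\vee S^0\vee S^4\vee S^8\vee\cdots,\qquad\cL(1)\simeq\Omega S^3\vee S^2\vee S^6\vee\cdots.
\]
For $n=4$ the four groups $R_*(q)$, $q\in Z$, have the Poincar\'e series $t^k(1-t^4)^{-2}$ with $k=0,2,2,4$; compare~\cite{AGS}.

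\subsection{The sphere of dimension four}
This is the first new case. Here $n=5$ and $q_0=\zeta$. The Poincar\'e series of $\cL(\zeta)$, of $\cL(1)$ and of $\Omega\Spin(5)$ are, respectively,
\[
\frac{2+t^2}{(1-t^4)(1-t^6)},\qquad\frac{1+2t^2}{(1-t^4)(1-t^6)},\qquad\frac{1+t^2}{(1-t^4)(1-t^6)}.
\]

\subsection{Exceptional flag varieties}
For $G_2$ we have $K=SU(2)\times SU(2)$. Our curves are the non-degenerate integral curves in $G_2/B$ described in~\cite{DZ}, which correspond to curves in $\R P^6$ whose Wilczynski invariants other than $\theta_6$ vanish. The space $\bigsqcup_{q\in Q}\cL(q)$ has Poincar\'e series $9(1-t^2)^{-2}$.

For $E_6$, $E_7$ and $E_8$ the group $K$ is $Sp(4)$, $SU(8)$ and $\Spin(16)$. The same space has Poincar\'e series $129\,\Pi(t)$, $257\,\Pi(t)$ and $513\,\Pi(t)$, respectively.

\section{Generalizations and discussion}\label{sec:disc}
\subsection{Closed curves}
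The proof of Lemma~\ref{lem:stalk} applies without change to positive \emph{periodic} functions $\kappa_i$ of class $H^r$, since they are also dense in $\cU$. So Theorems~\ref{thm1} and~\ref{thm2} hold for the corresponding spaces $\cL^{\mathrm{per}}(z)$.

The space of closed parametrized curves in $S^{n-1}$ with positive Wronskian is $SO(n)\times\bigl(\cL^{\mathrm{per}}(1)\sqcup\cL^{\mathrm{per}}(\zeta)\bigr)$. The second factor has free homology, with Poincar\'e series
\[
3\,\Pi(t)\quad(n\text{ odd}),\qquad\Bigl(2+\frac{t^{n-2}}{1+t^{n-2}}\Bigr)\Pi(t)\quad(n\text{ even}).
\]
At $t=0$ these are the numbers of components found in~\cite{Li,ShSh}. On even-dimensional spheres, Little's ratio of three to two thus persists in every degree.

\subsection{What remains open}
For spheres we determine the cells of a minimal model of $\cL(z)$, but not their attaching maps. In particular, we do not decide whether $\cL(z)$ is a wedge of $\Omega K$ with spheres for $n\ge5$, as it is for $n=3,4$. In the types $D$, $E$ and $G_2$ we do not determine the torsion of $R_*(q)$.

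For the types $B$, $C$ and $F_4$, the relation $L_iL_jL_i=L_j$ holds across the double bond in one order only. Lemma~\ref{lem:E} then no longer applies, and these types need a separate description of the category $\cA$.

\end{document}
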